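\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\B{\mathcal{B}}
\def\En{\mathcal{E}}
\def\M{\mathcal{M}}
\def\one{{\bf 1}}
\def\eps{\varepsilon}

\begin{document}

\title{Rough transport noise gives a Leray theory for the 3D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the 3D Navier-Stokes equations in velocity form, perturbed by an energy preserving transport noise of Kraichnan type with H\"older exponent $\alpha<1/6$ and any positive intensity. We prove that all Leray solutions are bounded in $L^2_tH^s_x$, for some $s>0$, uniformly in the viscosity. The inviscid limit therefore produces neither oscillations nor concentrations. For every datum of finite energy it yields a global weak solution of the stochastic Euler equations with nonincreasing energy. For small $\alpha$ these solutions satisfy weak-strong uniqueness and Leray's structure theorem: almost surely, their singular times form a compact set whose dimension is at most $1/2+o(1)$ as $\alpha\to0$.
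\end{abstract}

\section{Introduction}

Leray \cite{Leray} proved that the 3D Navier-Stokes equations have a global weak solution with nonincreasing energy for every datum of finite energy. This solution is regular outside a small compact set of times, and it coincides with the regular solution as long as the latter exists. No comparable theory is available for the 3D Euler equations. It is not even known whether a limit of Leray solutions, as the viscosity tends to zero, must solve them.

A main goal of the theory of \emph{regularization by noise} is to remove obstructions of this kind by a perturbation which has a physical meaning and adds no dissipation to the energy balance. In three dimensions, Flandoli and Luo \cite{FL} opened the way by showing that transport noise prevents vorticity blow-up in the Navier-Stokes equations. Their result holds with high probability, at fixed viscosity, for a strong noise chosen according to the size of the datum. Here we show that a fixed rough transport noise gives the \emph{Euler} equations a theory of Leray's type. The results hold for every intensity, for every datum of finite energy, for all times and with probability one.

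Section 1.1 recalls what is known about the inviscid limit, Section 1.2 discusses the noise, and Section 1.3 contains the statements.

\subsection{General remarks on the inviscid limit}

The energy inequality bounds Leray solutions in $L^\infty_tL^2_x$ uniformly in the viscosity. This is not enough to pass to the limit in $u\otimes u$, since the solutions may oscillate or concentrate. The available results are of three kinds.

(1) Weak limits generate measure-valued solutions \cite{DM}, in which the equation contains a defect. The same is true for the stochastic Euler equations \cite{BM,HZZ}.

(2) Convex integration gives weak solutions for every datum \cite{Wied}, but without the energy inequality. For certain data it gives infinitely many solutions satisfying that inequality \cite{DS}. Non-uniqueness persists under spatially smooth transport noise \cite{HLP}. These constructions do not identify the limit of Leray solutions.

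(3) If one \emph{assumes} that the energy spectrum decays as a power, uniformly in the viscosity, then Leray solutions converge strongly along subsequences to weak Euler solutions \cite{CG}.

We prove the hypothesis in (3) in the presence of noise.

\subsection{Smooth and rough transport noise}

The noise of \cite{FL} transports the vorticity without stretching it, and the authors point out that this limits its physical meaning. We let the noise transport the velocity. This model is derived in \cite{MR,DP}, and it formally preserves the kinetic energy. For it, Agresti \cite{Agr} recently proved global smoothness with high probability. See also \cite{ABL} for advection noise with logarithmic hyperviscosity. In these works too the noise is adapted to the size of the datum and the viscosity is fixed.

We use the power-law noise of Kraichnan \cite{Kra}, which is only H\"older continuous in space. It dissipates and regularizes passive scalars uniformly in the diffusivity \cite{Row,GGM,DGP,Row2}. Linear vector models are studied in \cite{BGM} and, by formal methods, in \cite{AAR}. Coghi and Maurelli \cite{CM} used this regularization to solve the 2D Euler equations in vorticity form, and there is now a rich theory for 2D active scalars \cite{BG,GLP,LT}. The energy estimate of \cite{CM} rests on a special structure: the noise acts on the vorticity and dissipates its $H^{-1}$ norm, which the nonlinearity preserves.

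This structure is absent in our problem, because the noise and the nonlinearity preserve the same norm. Both can only move energy between frequencies, and on a concentrated field the nonlinearity does so much faster than the noise. A priori it could therefore undo the whole effect of the noise. Noises which force a viscosity-independent loss of energy in the Navier-Stokes equations were constructed in \cite{HPZZ}. To our knowledge, however, strong compactness in the inviscid limit for general data had not been proved for the 3D equations with any fixed noise.

\subsection{Main results}

Let $\T^3=\R^3/(2\pi\Z)^3$, with normalized Lebesgue measure, and let $\Z^3_0=\Z^3\setminus\{0\}$. We denote by $H$ the space of real divergence free $L^2$ vector fields with zero mean, and by $\Pi$ the Leray projection. We write $\|\cdot\|$ for the $L^2$ norm, $\<\cdot,\cdot\>$ for the bilinear $L^2$ pairing, and $\|u\|_s^2=\sum_l|l|^{2s}|\hat u_l|^2$ for the square of the $H^s$ norm.

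As in \cite{FL}, for $k\in\Z^3_0$ let $\{a_{k,1},a_{k,2}\}$ be an orthonormal basis of $k^\perp$ with $a_{-k,j}=a_{k,j}$, and put $\sigma_{k,j}(x)=a_{k,j}e^{{\rm i}k\cdot x}$. Let $W^{k,j}$ be complex Brownian motions with
$$\overline{W^{k,j}}=W^{-k,j},\qquad [W^{k,j},W^{k',j'}]_t=2t\,\delta_{k,-k'}\delta_{j,j'}.$$
Given an intensity $\kappa>0$ and an exponent $\alpha\in(0,1/6)$, set
$$\theta_k=\sqrt\kappa\,|k|^{-3/2-\alpha}.$$
The field $\sum_{k,j}\theta_k\sigma_{k,j}W^{k,j}_t$ is real, divergence free, and H\"older continuous in space of every order less than $\alpha$. For $\nu\ge0$ we study
\begin{equation}\label{eq}
\d u+\Pi(u\cdot\nabla u)\,\d t=\nu\Delta u\,\d t+\sum_{k,j}\theta_k\Pi(\sigma_{k,j}\cdot\nabla u)\circ\d W^{k,j}_t .
\end{equation}
As usual, the equation is understood in It\^o form, with the Stratonovich-It\^o corrector
$$Su=\sum_{k,j}\theta_k^2\,\Pi\big[\sigma_{k,j}\cdot\nabla\Pi(\sigma_{-k,j}\cdot\nabla u)\big].$$

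\begin{definition}
Let $u_0\in H$. Take a filtered probability space satisfying the usual conditions, Brownian motions $W^{k,j}$ with respect to its filtration, and a stopping time $\tau$. A \emph{weak solution} of \eqref{eq} on $[0,\tau]$ is an adapted process $u$, with weakly continuous paths in $H$, such that for every trigonometric polynomial $v\in H$, a.s.\ for all finite $t\le\tau$,
$$\<u_t,v\>=\<u_0,v\>+\int_0^t\<u,\,u\cdot\nabla v+\nu\Delta v+Sv\>\,\d t'-\sum_{k,j}\theta_k\int_0^t\<u,\sigma_{k,j}\cdot\nabla v\>\,\d W^{k,j}.$$
A \emph{Leray solution} is a weak solution with $\tau=\infty$ such that, a.s., for $t_0=0$ and for almost every $t_0>0$,
\begin{equation}\label{energy}
\|u_t\|^2+2\nu\int_{t_0}^t\|\nabla u\|^2\,\d t'\le\|u_{t_0}\|^2\qquad\text{for all }t\ge t_0 .
\end{equation}
If $\nu=0$ the integral is omitted. The probability space and the Brownian motions are part of the solution.
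\end{definition}

For $\nu>0$, Leray solutions exist for every $u_0\in H$; see Section 4. Our basic result is a bound which does not involve $\nu$.

\begin{theorem}[Uniform regularity]\label{thm-reg}
Let $\alpha\in(0,1/6)$ and
$$0\le s<s_\alpha:=\frac{1-6\alpha}{1-4\alpha}.$$
There is $C=C(\alpha,s)$ such that for all $\kappa>0$, $\nu>0$ and $u_0\in H$, every Leray solution of \eqref{eq} satisfies
\begin{equation}\label{main-bound}
\E\int_0^\infty\|u_t\|_s^2\,\d t\le \frac C\kappa\,\|u_0\|^2\Big(1+\frac{\|u_0\|^2}{\kappa^2}\Big)^{1-s_\alpha}.
\end{equation}
\end{theorem}

Let $\mathcal X=L^2_{\rm loc}([0,\infty);H)\cap C([0,\infty);H^{-1})$, with the topology of strong convergence on bounded time intervals.

\begin{theorem}[Inviscid limit]\label{thm-limit}
Let $\alpha\in(0,1/6)$, $\kappa>0$ and $u_0\in H$. Let $u^n$ be any Leray solutions with datum $u_0$ and positive viscosities $\nu_n\to0$. Then the laws of $u^n$ are tight on $\mathcal X$. Each limit point is the law of a Leray solution of the stochastic Euler equations, namely \eqref{eq} with $\nu=0$, and this solution satisfies \eqref{main-bound}. In particular, the stochastic Euler equations have a global Leray solution for every $u_0\in H$.
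\end{theorem}

We call \emph{vanishing viscosity solution} any Leray solution of the stochastic Euler equations whose law is such a limit point. By \eqref{energy} and \eqref{main-bound}, its energy tends to zero a.s., although the equation contains no viscosity.

Solutions cannot be expected to be smooth, since even a passive scalar fails to reach $H^{1-\alpha}$ under this noise \cite{DGP}. The role of regular solutions is played by those which are bounded in $H^s$ with $s>1/2+2\alpha$, a class in which pathwise uniqueness holds (Lemma \ref{lem-uniq}).

\begin{theorem}[Structure theorem]\label{thm-structure}
For all $s,d\in(1/2,1)$ there is $\alpha_0=\alpha_0(s,d)\in(0,1/6)$ with the following property. Let $\alpha<\alpha_0$, $\kappa>0$, $u_0\in H$, and let $u$ be a vanishing viscosity solution.
\begin{itemize}
\item[\rm(i)] Almost surely there is a compact set $\Sigma\subset[0,\infty)$, of zero $d$-dimensional Hausdorff measure, such that $u:[0,\infty)\setminus\Sigma\to H^s$ is continuous. If $u_0\in H^1$, then $0\notin\Sigma$.
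\item[\rm(ii)] Let $v$ be a weak solution of the stochastic Euler equations on $[0,\tau]$, with the same filtration, Brownian motions and datum as $u$. If $\sup_{t\le\tau}\|v_t\|_s<\infty$ a.s., then $u=v$ on $[0,\tau]$ a.s.
\end{itemize}
\end{theorem}

Since $\Sigma$ is bounded, the solution is eventually regular. The value $1/2$ is the Leray-Scheffer bound for the deterministic Navier-Stokes equations \cite{Leray,Sch}. For partial regularity of viscous stochastic equations see \cite{FR,Agr2}.

\begin{remark}\rm
We do not prove that $\Sigma$ is empty, nor uniqueness after the first singular time. The bound \eqref{main-bound} diverges as $\kappa\to0$, so it gives no information on the deterministic problem. We do not know whether Theorem \ref{thm-limit} holds for $\alpha\ge1/6$.
\end{remark}

Section 2 describes how the noise moves energy between frequencies and explains the idea of the proof. Theorems \ref{thm-reg}, \ref{thm-limit} and \ref{thm-structure} are proved in Sections 3, 4 and 5. Section 6 contains two lattice computations.

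\section{Notations, energy transfer and heuristic discussions}

Let $\Pi_l$ be the orthogonal projection onto $l^\perp$. Since $a_{k,j}\cdot k=0$, the Fourier coefficient of $\Pi(\sigma_{k,j}\cdot\nabla u)$ at $l+k$ is ${\rm i}(a_{k,j}\cdot l)\Pi_{l+k}\hat u_l$, and
\begin{equation}\label{S}
(Su)^\wedge_l=-\sum_{k,j}\theta_k^2(a_{k,j}\cdot l)^2\,\Pi_l\Pi_{l+k}\hat u_l .
\end{equation}
Terms with $l+k=0$ vanish. For distinct $l,l'\in\Z^3_0$ and $k=l'-l$, define
\begin{equation}\label{pi}
\pi_{l,l'}(u)=2\theta_k^2\sum_j(a_{k,j}\cdot l)^2|\Pi_{l'}\hat u_l|^2
=2\kappa\,\frac{|l\times l'|^2}{|l-l'|^{5+2\alpha}}\,|\Pi_{l'}\hat u_l|^2 .
\end{equation}
This is the mean rate at which the noise sends energy from $l$ to $l'$. For passive scalars such a description goes back to \cite{Kra}; see also \cite{GGM,Row2}. We shall use
\begin{equation}\label{pi-upper}
\pi_{l,l'}(u)\le2\kappa\min(|l|,|l'|)^2\,|l-l'|^{-3-2\alpha}|\hat u_l|^2 .
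\end{equation}

A \emph{weight} is an even function $g:\Z^3_0\to[0,\infty)$ of the form $g=g_\infty+\psi$, where $g_\infty\in\{0,1\}$ and $\sup_l|l|^3|\psi(l)|<\infty$. For $u\in H$ we set
\begin{align*}
Q_g(u)&=\sum_lg(l)|\hat u_l|^2, &
N_g(u)&=2\<u,\,u\cdot\nabla\psi(D)u\>,\\
\Phi^\pm_g(u)&=\sum_{l,l'}\pi_{l,l'}(u)\,\big(g(l')-g(l)\big)_\pm, &
\Gamma_g(u)&=\sum_{l,l'}\pi_{l,l'}(u)\,\frac{(g(l')-g(l))_+^2}{g(l')},
\end{align*}
with $0/0=0$, and $\Phi_g=\Phi^+_g-\Phi^-_g$. We define $Q_\psi$ in the same way as $Q_g$. By \eqref{pi-upper} and the decay of $\psi$, these quantities are given by absolutely convergent series and are bounded on bounded subsets of $H$. Note that $\Gamma_g\le\Phi_g^+$.

For a Leray solution put $\En_t=\lim_{\eps\downarrow0}\eps^{-1}\int_t^{t+\eps}\|u\|^2\,\d t'$. By \eqref{energy}, the process $\En$ is adapted and right-continuous, $\En_t=\|u_t\|^2$ for almost every $t$, and
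\begin{equation}\label{E-mono}
t\mapsto\En_t+2\nu\int_0^t\|\nabla u\|^2\,\d t'\quad\text{is nonincreasing}.
\end{equation}
Weak continuity gives $\En_t\ge\|u_t\|^2$ for all $t$, and hence $\En_0=\|u_0\|^2$.

\begin{lemma}\label{lem-ito}
Let $u$ be a Leray solution and $g$ a weight. The process $Y_g=g_\infty\En+Q_\psi(u)$ is nonnegative, equals $Q_g(u)$ at almost every time, and satisfies
\begin{equation}\label{ito}
\d Y_g=g_\infty\,\d\En+\big[\Phi_g(u)+N_g(u)-2\nu Q_\psi(\nabla u)\big]\,\d t+\d\M ,
\end{equation}
where $\M$ is a continuous martingale with
\begin{equation}\label{qv}
\d[\M]\le4\,Q_g(u)\,\Gamma_g(u)\,\d t .
\end{equation}
If $g$ is a nondecreasing function of $|l|$, the constant $4$ can be replaced by $2$.
\end{lemma}

\begin{proof}
Apply It\^o's formula to $|\hat u_l|^2$. By \eqref{S} the corrector contributes $-\sum_{l'}\pi_{l,l'}$, and the quadratic variation contributes $\sum_{l'}\pi_{l',l}$. Multiplying by $\psi(l)$ and summing gives \eqref{ito}, with
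$$\d\M=2\sum_{k,j}\theta_kX_{k,j}\,\d W^{k,j},\qquad X_{k,j}=-\<u,\sigma_{k,j}\cdot\nabla\psi(D)u\>.$$
The decay of $\psi$ and the bound $\|u_t\|\le\|u_0\|$ justify the summation, and show that $\d[\M]/\d t=8\sum_{k,j}\theta_k^2|X_{k,j}|^2$ is bounded.

In Fourier variables, $X_{k,j}=\sum_l\psi(l+k)\,{\rm i}(a_{k,j}\cdot l)\,\hat u_l\cdot\hat u_{-l-k}$. The involution $l\mapsto-l-k$ changes the sign of $a_{k,j}\cdot l$ and exchanges $\psi(l+k)$ with $\psi(l)$. Grouping the terms in pairs, we get
$$X_{k,j}=\sum_l\big(g(l+k)-g(l)\big)_+\,{\rm i}(a_{k,j}\cdot l)\,\Pi_{l+k}\hat u_l\cdot\hat u_{-l-k}.$$
Let $A_k=\{l':g(l')>g(l'-k)\}$. By the Cauchy-Schwarz inequality,
$$|X_{k,j}|^2\le\Big(\sum_{l'\in A_k}g(l')|\hat u_{l'}|^2\Big)\sum_l\frac{(g(l+k)-g(l))_+^2}{g(l+k)}(a_{k,j}\cdot l)^2|\Pi_{l+k}\hat u_l|^2 .$$
The first factor is at most $Q_g(u)$, and \eqref{qv} follows from \eqref{pi}. If $g$ is nondecreasing in $|l|$, then $A_k\subset\{l':l'\cdot k>0\}$. Since $|\hat u_{-l'}|=|\hat u_{l'}|$, the first factor is then at most $Q_g(u)/2$.
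\end{proof}

The next lemma says that the noise moves energy towards high frequencies. It is proved in Section 6.

\begin{lemma}\label{lem-lattice}
Let $u\in H$ and $l\in\Z^3_0$.
\begin{itemize}
\item[\rm(i)] There is an absolute constant $c>0$ such that, for all $\lambda\ge|l|$,
$$\sum_{|l'|\ge4\lambda}\pi_{l,l'}(u)\ge\frac{c\kappa}\alpha\,|l|^2\lambda^{-2\alpha}|\hat u_l|^2 .$$
\item[\rm(ii)] There are positive $c,C,L_0$, depending only on $\alpha$, such that
$$\sum_{l'}\pi_{l,l'}(u)\Big(1-\frac{|l|^3}{|l'|^3}\Big)\ge\kappa\Big(c|l|^{2-2\alpha}-C\one_{\{|l|<L_0\}}\Big)|\hat u_l|^2\,,$$
and the series converges absolutely.
\end{itemize}
\end{lemma}

From now on $\mu$ and $\lambda$ are dyadic numbers $1,2,4,\dots$. We use two families of weights, both with $g_\infty=1$:
$$g_\mu(l)=\Big(1+\frac{\mu^3}{|l|^3}\Big)^{-2/3},\qquad G_\mu(l)=\min\Big\{1,\Big(\frac{2|l|}\mu-1\Big)_+\Big\}.$$
We put
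$$h_\mu=Q_{g_\mu}(u),\qquad \ell_\mu=\mu^{-2}\sum_{|l|\le\mu}|l|^2|\hat u_l|^2,\qquad m_\mu=\kappa\mu^{2-2\alpha}.$$
With $x=|l|/\mu$ we have $g_\mu(l)=x^2(1+x^3)^{-2/3}$, so that
\begin{equation}\label{g-size}
\tfrac12\min(x^2,1)\le g_\mu(l)\le\min(x^2,1).
\end{equation}
It follows that $h_\mu\le\mu^{-2}\|\nabla u\|^2$ and
\begin{equation}\label{h-ell}
h_\mu\le4\sum_{\lambda\ge\mu}\ell_\lambda .
\end{equation}
The formula for $g_\mu$ also shows that
\begin{equation}\label{h-mono}
(\mu/\lambda)^2h_\mu\le h_\lambda\le h_\mu\qquad\text{for }\lambda\ge\mu .
\end{equation}

\begin{lemma}\label{lem-upper}
Let $g=g_\mu$ or $g=G_\mu$, and $u\in H$. Then
$$\Phi_g^+(u)\le C_\alpha\,m_\mu h_\mu,\qquad |N_g(u)|\le C\mu^{5/2}h_\mu^{3/2},$$
where $C$ is absolute and $C_\alpha$ depends only on $\alpha$.
\end{lemma}

\begin{proof}
In both cases $g(l)=\gamma(x)$, where $\gamma$ increases from $0$ to $1$ and $\gamma'(x)\le C\min(x,x^{-4})$. Hence, with $R=\max(\mu,|l|)$,
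$$\big(g(l+k)-g(l)\big)_+\le C(\mu/R)^3\min(1,|k|/R).$$
Since $\sum_k|k|^{-3-2\alpha}\min(1,|k|/R)\le C_\alpha R^{-2\alpha}$, the first bound follows from \eqref{pi-upper} and \eqref{g-size}.

For the second bound, let $v$ be the part of $u$ with frequencies $|l|\le\mu$, and put $w=u-v$, $z=(1-g)(D)u$ and $h=h_\mu$. We have $g\le Cx^2$ and $1-g\le Cx^{-3}$, so \eqref{g-size} gives
$$\|w\|+\|z-v\|\le Ch^{1/2},\qquad\|\nabla v\|+\|\nabla z\|\le C\mu h^{1/2}.$$
The Cauchy-Schwarz inequality on Fourier series, with $\sum_{|l|\le\mu}|l|^{-2}\le C\mu$ and $\sum_l\min(1,x^{-4})\le C\mu^3$, gives
$$\|v\|_{L^\infty}\le C\mu^{3/2}h^{1/2},\qquad\|\nabla z\|_{L^\infty}\le C\mu^{5/2}h^{1/2}.$$
Finally, since $\<v,v\cdot\nabla v\>=0$,
$$-\tfrac12N_g(u)=\<w,w\cdot\nabla z\>+\<w,v\cdot\nabla z\>+\<v,w\cdot\nabla z\>-\<z-v,v\cdot\nabla v\>.$$
Each of the four terms is bounded by $C\mu^{5/2}h^{3/2}$.
\end{proof}

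We end this section with the idea of the proof; nothing below relies on this discussion. The noise sends energy across the frequency $\mu$ at a rate of order $m_\mu h_\mu$, and the nonlinearity can send it back at a rate of at most $\mu^{5/2}h_\mu^{3/2}$. Thus the noise dominates when $h_\mu\ll\kappa^2\mu^{-1-4\alpha}$. For large data this fails, and a direct estimate does not close.

At positive viscosity, however, for almost every time the noise dominates above some finite frequency $\Lambda(t)$. At that frequency the flux is of order $\kappa^3\Lambda^{1-6\alpha}$, and this energy is really lost. If $\alpha<1/6$, a large $\Lambda(t)$ therefore forces fast dissipation, and the energy inequality limits the time for which this can last.

The frequency $\Lambda(t)$ is a relative of the dissipation wavenumber of \cite{CS}. To discard the times when the nonlinearity dominates, we apply It\^o's formula to a bounded concave function of $h_\mu$, in the spirit of \cite{FGT}. Concavity produces an It\^o term of the wrong sign, as large as the flux itself. The constant $2$ in Lemma \ref{lem-ito} and the particular choice of $g_\mu$ allow us to absorb it for all $\alpha<1/6$. The same threshold appears for the deterministic equations with dissipation $(-\Delta)^{1-\alpha}$, where it is the limit of the Leray-Scheffer argument on singular times \cite{JW}.

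\section{The estimate uniform in the viscosity}

In this section $c$ and $C$ are positive constants depending only on $\alpha$. We first show that the flux dominates the It\^o term.

\begin{proposition}\label{prop-flux}
There is $\mu_0=\mu_0(\alpha)$ such that, for all $\mu\ge\mu_0$ and $u\in H$,
$$\Phi_{g_\mu}(u)-6\alpha\,\Gamma_{g_\mu}(u)\ge c\,m_\mu\ell_\mu .$$
\end{proposition}

\begin{proof}
Write $g=g_\mu(l)$, $g'=g_\mu(l')$ and $x=|l|/\mu$. Then
$$\frac g{g'}=(1-y)^{2/3},\qquad y=\frac{1-|l|^3/|l'|^3}{1+x^3}<1 .$$
By concavity $(1-y)^{2/3}\le1-\frac23y$. Hence
$$(g'-g)-\frac{(g'-g)_+^2}{g'}\ge(g'-g)-\frac{(g'-g)^2}{g'}=g\Big(1-\frac g{g'}\Big)\ge\frac{2g}{3(1+x^3)}\Big(1-\frac{|l|^3}{|l'|^3}\Big).$$
Multiply by $\pi_{l,l'}$ and sum, first over $l'$ and then over $l$. For $\mu\ge L_0$, Lemma \ref{lem-lattice}(ii) gives
$$\Phi_{g_\mu}-\Gamma_{g_\mu}\ge-C\kappa\sum_{|l|<L_0}g_\mu(l)|\hat u_l|^2\ge-C\kappa\,\ell_\mu .$$
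If $|l|\le\mu$ and $|l'|\ge4\mu$, then $(g'-g)_+^2/g'\ge1/10$. So Lemma \ref{lem-lattice}(i) gives $\Gamma_{g_\mu}\ge c\,m_\mu\ell_\mu$. Therefore
$$\Phi_{g_\mu}-6\alpha\Gamma_{g_\mu}\ge\big[c(1-6\alpha)\mu^{2-2\alpha}-C\big]\kappa\,\ell_\mu ,$$
which proves the claim for large $\mu$.
\end{proof}

For a parameter $\eps\in(0,1)$, to be fixed below, define the thresholds
$$\delta_\mu=\eps^2\kappa^2\mu^{-1-4\alpha}.$$
They satisfy
\begin{equation}\label{delta}
\mu^{5/2}\delta_\mu^{1/2}=\eps\,m_\mu,\qquad m_\mu\delta_\mu=\eps^2\kappa^3\mu^{1-6\alpha},\qquad\mu^2\delta_\mu=\eps^2\kappa^2\mu^{1-4\alpha}.
\end{equation}
The next lemma controls every scale by the higher scales at which the noise dominates.

\begin{lemma}\label{lem-cover}
For every $u\in H\cap H^1$ and every $\mu$,
$$m_\mu\min(h_\mu,\delta_\mu)\le16\sum_{\lambda\ge\mu}\Big(\frac\mu\lambda\Big)^{1-6\alpha}m_\lambda\ell_\lambda\,\one_{\{h_\lambda\le\delta_\lambda\}}.$$
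\end{lemma}

\begin{proof}
Since $h_\lambda\le\lambda^{-2}\|\nabla u\|^2$ and $\lambda^2\delta_\lambda\to\infty$, there is a smallest dyadic $\Lambda\ge\mu$ such that $h_\lambda\le\delta_\lambda$ for all $\lambda\ge\Lambda$.

If $\Lambda=\mu$, the claim follows from \eqref{h-ell}, because $m_\mu/m_\lambda\le(\mu/\lambda)^{1-6\alpha}$.

If $\Lambda>\mu$, then $h_{\Lambda/2}>\delta_{\Lambda/2}>\delta_\Lambda$. By \eqref{h-mono} and \eqref{h-ell}, $\delta_\Lambda\le4h_\Lambda\le16\sum_{\lambda\ge\Lambda}\ell_\lambda$. As $\delta_\lambda$ decreases with $\lambda$, this gives $1\le16\sum_{\lambda\ge\Lambda}\ell_\lambda/\delta_\lambda$. Multiply by $m_\mu\delta_\mu$ and use \eqref{delta}.
\end{proof}

We can now prove the main estimate.

\begin{proposition}\label{prop-key}
There is $\eps=\eps(\alpha)$ such that every Leray solution with $\nu>0$ satisfies
$$K:=\sup_{\mu\ge\mu_0}\ m_\mu\,\E\int_0^\infty\min(h_\mu,\delta_\mu)\,\d t\le C\|u_0\|^2 .$$
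\end{proposition}

\begin{proof}
Since $m_\mu h_\mu\le\kappa\|\nabla u\|^2$, the energy inequality shows that $K$ is finite and that $u_t\in H^1$ for almost every $t$. These are the only uses of $\nu>0$. Let $n\ge1$ be an integer and $M=2^{n(1-4\alpha)}$. The constants $c,C$ below do not depend on $\eps$ or $n$.

\emph{Step 1: It\^o's formula at one scale.} Fix $\mu\ge\mu_0$ and drop the subscripts $\mu$ and $g_\mu$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Define $\phi$ on $[0,\infty)$ by
$$\phi(0)=0,\qquad\phi'(y)=\Big(1+\frac y\delta\Big)^{-6\alpha}\chi\Big(\frac y{M\delta}\Big).$$
Then $\phi$ is concave, $0\le\phi'\le1$, $\phi'\ge1/2$ on $[0,\delta]$, and
\begin{equation}\label{phi}
y\phi''(y)\ge-6\alpha\,\phi'(y)-CM^{-6\alpha}\one_{[M\delta,2M\delta]}(y).
\end{equation}

Apply It\^o's formula to $\phi(Y)$, where $Y=Y_{g_\mu}$. Since $0\le\phi'\le1$ and $\En$ is nonincreasing, the contribution of $\d\En$ on $[0,T]$, including its jumps, is at least $\En_T-\En_0$. The viscous term in \eqref{ito} is nonnegative, because $\psi=g_\mu-1\le0$. Moreover $\d[\M]\le2h\Gamma\,\d t$. Therefore
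$$\E\int_0^T\Big[\phi'(h)(\Phi+N)+h\phi''(h)\,\Gamma\Big]\d t\le\E\big[\phi(Y_T)+\En_0-\En_T\big]\le\|u_0\|^2,$$
where the last step uses $\phi(Y_T)\le Y_T\le\En_T$.

By \eqref{phi}, the integrand is at least
$$\phi'(h)(\Phi-6\alpha\Gamma)-\phi'(h)|N|-CM^{-6\alpha}\,\Gamma\,\one_{\{M\delta\le h\le2M\delta\}}.$$
By Proposition \ref{prop-flux}, the first term is at least $c\,m\ell\,\one_{\{h\le\delta\}}$. Lemma \ref{lem-upper} and \eqref{delta} give
$$\phi'(h)|N|\le C\mu^{5/2}h^{3/2}\one_{\{h\le2M\delta\}}\le C\eps M^{3/2}\,m\min(h,\delta).$$
In the last term we use $\Gamma\le\Phi^+\le Cmh$. Letting $T\to\infty$, we obtain
\begin{equation}\label{one-scale}
c\,\E\int_0^\infty m_\mu\ell_\mu\one_{\{h_\mu\le\delta_\mu\}}\d t\le\|u_0\|^2+C\eps M^{3/2}K+CM^{1-6\alpha}m_\mu\delta_\mu\,\E\int_0^\infty\one_{\{h_\mu\ge M\delta_\mu\}}\d t .
\end{equation}

\emph{Step 2: the last term is controlled by a higher scale.} The definition of $K$ gives
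\begin{equation}\label{bad-times}
\E\int_0^\infty\one_{\{h_\lambda\ge\delta_\lambda\}}\,\d t\le\frac K{m_\lambda\delta_\lambda},\qquad\lambda\ge\mu_0 .
\end{equation}
Take $\lambda=2^n\mu$. If $h_\mu\ge M\delta_\mu$, then \eqref{h-mono} gives $h_\lambda\ge4^{-n}M\delta_\mu=\delta_\lambda$. Hence the last term of \eqref{one-scale} is at most
$$CM^{1-6\alpha}\,2^{-n(1-6\alpha)}K=C\,2^{-4\alpha(1-6\alpha)n}K .$$

\emph{Step 3: conclusion.} The resulting bound on the left side of \eqref{one-scale} holds for every $\mu\ge\mu_0$. Insert it in Lemma \ref{lem-cover}. The geometric series converges because $\alpha<1/6$, and we get
$$K\le C\|u_0\|^2+C\big(\eps M^{3/2}+2^{-4\alpha(1-6\alpha)n}\big)K .$$
Choose first $n$ and then $\eps$ so that the coefficient of $K$ on the right is at most $1/2$. Since $K$ is finite, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-reg}]
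Let $\mu\ge\mu_0$ and $y\ge\delta_\mu$. Let $\lambda\ge\mu$ be the largest dyadic number with $\lambda^2\delta_\lambda\le\mu^2y$. By \eqref{delta}, $\lambda^{1-4\alpha}\ge c\mu^2y/\kappa^2$. By \eqref{h-mono}, $h_\mu\ge y$ implies $h_\lambda\ge\delta_\lambda$. So \eqref{bad-times} gives
$$\E\int_0^\infty\one_{\{h_\mu\ge y\}}\,\d t\le CK\kappa^{-3}\lambda^{-(1-6\alpha)}\le CK\kappa^{-3}\Big(\frac{\mu^2y}{\kappa^2}\Big)^{-s_\alpha}.$$
We have $h_\mu\le\|u_0\|^2$ and $s_\alpha<1-\alpha$. Integrating in $y$, we obtain
$$\E\int_0^\infty h_\mu\,\d t\le\frac K{m_\mu}+\frac{CK}\kappa\Big(\frac{\|u_0\|^2}{\kappa^2}\Big)^{1-s_\alpha}\mu^{-2s_\alpha}\le\frac{CK}\kappa\Big(1+\frac{\|u_0\|^2}{\kappa^2}\Big)^{1-s_\alpha}\mu^{-2s_\alpha}.$$
By \eqref{g-size}, $\|u\|_s^2\le C\sum_{\mu\ge\mu_0}\mu^{2s}h_\mu$. Summing over $\mu$ and using Proposition \ref{prop-key} gives \eqref{main-bound}.
\end{proof}

\section{The inviscid limit}

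With Theorem \ref{thm-reg} at hand, we can use the classical compactness method \cite{FG}.

\begin{proof}[Proof of Theorem \ref{thm-limit}]
\emph{Step 1: tightness.} We have $\|u^n_t\|\le\|u_0\|$. For each $l$, the drift of $\hat u^n_l$ and the rate of its quadratic variation are therefore bounded uniformly in $n$. The Burkholder-Davis-Gundy inequality gives
$$\E|\hat u_l^n(t)-\hat u_l^n(t')|^4\le C_l|t-t'|^2,\qquad|t-t'|\le1 .$$
By Kolmogorov's criterion each Fourier coefficient is tight in $C([0,\infty);\mathbb C^3)$. Together with the bound in $H$, this makes the laws of $u^n$ tight in $C([0,\infty);H^{-1})$.

Fix $s\in(0,s_\alpha)$. The inequality $\|w\|\le\|w\|_{-1}^{s/(1+s)}\|w\|_s^{1/(1+s)}$ shows that the intersection of a compact subset of $C([0,\infty);H^{-1})$ with $\{w:\int_0^\infty\|w\|_s^2\,\d t\le R\}$ is compact in $\mathcal X$. Tightness on $\mathcal X$ now follows from \eqref{main-bound} and Chebyshev's inequality.

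\emph{Step 2: the equation.} Take a subsequence along which the laws converge, and let $W^n$ be the family of Brownian motions driving $u^n$. After a further extraction, Skorokhod's theorem allows us to assume that $u^n\to u$ in $\mathcal X$ a.s., and that each component of $W^n$ converges a.s., locally uniformly, to the corresponding component of a family $W$. The increments of $W^n$ after time $t$ are independent of $(u^n,W^n)|_{[0,t]}$, and this property passes to the limit. So $W$ is a family of Brownian motions for the usual augmentation of the filtration generated by $(u,W)$. The paths of $u$ are bounded in $H$ and continuous in $H^{-1}$, hence weakly continuous in $H$.

Let $v\in H$ be a trigonometric polynomial. Since $u^n\otimes u^n\to u\otimes u$ in $L^1((0,T)\times\T^3)$, the time integrals in the weak formulation converge, and the viscous one tends to zero. Moreover
$$\sum_{k,j}\theta_k^2\int_0^T|\<u^n-u,\sigma_{k,j}\cdot\nabla v\>|^2\,\d t\le C_v\int_0^T\|u^n-u\|^2\,\d t\to0 .$$
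Convergence of the integrands in $L^2(0,T;\ell^2)$ and locally uniform convergence of the Brownian motions imply that the stochastic integrals converge in probability in $L^2(0,T)$ \cite[Lemma 2.1]{DGT}. By continuity in time, $u$ is a weak solution with $\nu=0$.

\emph{Step 3: the inequalities.} Fix a path. Along a subsequence, $\|u^n_{t_0}\|\to\|u_{t_0}\|$ for almost every $t_0$ and for $t_0=0$, while $u^n_t\to u_t$ weakly in $H$ for every $t$. Lower semicontinuity gives \eqref{energy}. Fatou's lemma gives \eqref{main-bound}.

\emph{Step 4: existence for $\nu>0$.} Let $P_n$ be the projection on the frequencies $|l|\le n$. Consider the finite-dimensional Stratonovich equation obtained by applying $P_n$ to \eqref{eq} and to $u_0$. Its solution satisfies \eqref{energy} with equality, so it is global and bounded in $L^2(0,\infty;H^1)$ uniformly in $n$. Its corrector is \eqref{S} with the sum restricted to $|l+k|\le n$, which converges to $S$ on each mode. Steps 1 to 3 apply with $s=1$ and $\nu$ fixed, and produce a Leray solution. The last assertion of the theorem follows.
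\end{proof}

\section{Singular times and weak-strong uniqueness}

Let $b_\mu=G_\mu-G_{2\mu}$. This is a weight with $g_\infty=0$. It is supported in $\{\mu/2<|l|<2\mu\}$ and has Lipschitz constant at most $2/\mu$. For every dyadic $\Lambda$ we have $\sum_{\mu<\Lambda}b_\mu+G_\Lambda=1$ on $\Z^3_0$.

Fix $r\in(1/2,1)$ and an integer $q\ge2$ with $r+1/q<1$. Define the Besov norm
$$\|u\|_\B^{2q}=\sum_\mu\mu^{2qr}Q_{b_\mu}(u)^q .$$
Then $H^r\subset\B\subset H^{r'}$ for every $r'<r$. For $2\alpha<r-1/2$ put
$$\beta=\frac{2-2\alpha}{r-1/2-2\alpha},\qquad
T_L=\begin{cases}\infty,&0<L\le\kappa,\\ \kappa^{\beta-1}L^{-\beta},&L>\kappa.\end{cases}$$
We first show that regularity persists for a time which does not depend on the viscosity.

\begin{proposition}\label{prop-persist}
There are $\alpha_1>0$ and $C$, depending only on $r$ and $q$, such that the following holds for $\alpha<\alpha_1$. Let $u$ be a Leray solution with $\nu>0$, or a vanishing viscosity solution. Then, for $t_0=0$ and for almost every $t_0>0$,
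\begin{equation}\label{persist}
\P\Big(\|u_{t_0}\|_r<R,\ \sup_{t_0\le t\le t_0+T_L}\|u_t\|_\B>L\Big)\le C\Big(\frac RL\Big)^{2q}\qquad\text{for all }R,L>0 .
\end{equation}
\end{proposition}

\begin{proof}
We take $\alpha_1$ small enough that $2\alpha<r-1/2$ and $r<s_\alpha$ for $\alpha<\alpha_1$. In this proof $c$ and $C$ depend only on $r$ and $q$. Assume first that $\nu>0$. Fix a large dyadic $\Lambda$, and put $Y_\mu=Y_{b_\mu}$ for $\mu<\Lambda$ and $Y_\Lambda=Y_{G_\Lambda}$. At almost every time, for $\mu\le\Lambda$,
$$Y_\mu\le Ch_\mu,\qquad h_\mu\le C\sum_{\lambda\le\Lambda}\min(\lambda^2/\mu^2,1)\,Y_\lambda .$$
Since $0<r<r+1/q<1$, Young's inequality for convolutions gives
\begin{equation}\label{hardy}
\sum_{\mu\le\Lambda}\mu^{2qa}h_\mu^q\le C\sum_{\mu\le\Lambda}\mu^{2qa}Y_\mu^q\qquad\text{for all }a\in[r,r+1/q].
\end{equation}

\emph{Step 1: one block.} We claim that for $\mu\le\Lambda$, up to the differential of a martingale,
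\begin{equation}\label{block}
\d Y_\mu^q\le\Big[-\frac c\alpha\,m_\mu Y_\mu^q+C\big(m_\mu+\mu^{5/2}h_\mu^{1/2}\big)h_\mu^q\Big]\d t .
\end{equation}

Let $\mu<\Lambda$. Keeping only the transfers to $|l'|\ge8\mu$, Lemma \ref{lem-lattice}(i) gives $\Phi^-_{b_\mu}\ge(c/\alpha)m_\mu Y_\mu$. Next we show that $\Phi^+_{b_\mu}\le Cm_\mu h_\mu$, with $C$ independent of $\alpha$. Only the terms with $|l'|<2\mu$ contribute.
\begin{itemize}
\item If $|l|\le4\mu$, then $|l-l'|\le6\mu$. By \eqref{pi-upper} and the Lipschitz bound on $b_\mu$, the sum over $l'$ is at most
$$C\kappa|l|^2|\hat u_l|^2\mu^{-1}\sum_{0<|k|\le6\mu}|k|^{-2-2\alpha}\le Cm_\mu\frac{|l|^2}{\mu^2}|\hat u_l|^2 .$$
\item If $|l|>4\mu$, there are at most $C\mu^3$ terms. By \eqref{pi-upper} each is at most $C\kappa\mu^{-1-2\alpha}|\hat u_l|^2$.
\end{itemize}
The bound on $\Phi^+_{b_\mu}$ now follows from \eqref{g-size}. Also $N_{b_\mu}=N_{G_\mu}-N_{G_{2\mu}}$, so $|N_{b_\mu}|\le C\mu^{5/2}h_\mu^{3/2}$ by Lemma \ref{lem-upper}. The viscous term in \eqref{ito} is nonpositive. By \eqref{qv}, the It\^o term in $\d Y_\mu^q$ is at most $2q(q-1)Y_\mu^{q-1}\Phi^+_{b_\mu}\,\d t$. This proves \eqref{block} for $\mu<\Lambda$.

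For the last block we use the viscosity. By \eqref{E-mono},
$$\d\En-2\nu Q_{G_\Lambda-1}(\nabla u)\,\d t\le-2\nu Q_{G_\Lambda}(\nabla u)\,\d t\le-\tfrac12\nu\Lambda^2Y_\Lambda\,\d t .$$
The jumps of $Y_\Lambda$ are negative and can only decrease $Y_\Lambda^q$. By Lemma \ref{lem-upper}, the flux and the It\^o term together contribute at most
$$C_{\alpha,q}\,m_\Lambda h_\Lambda Y_\Lambda^{q-1}\le m_\Lambda h_\Lambda^q+C'_{\alpha,q}\,m_\Lambda Y_\Lambda^q .$$
The nonlinear term is estimated as before. Since $m_\Lambda/\Lambda^2\to0$, we obtain \eqref{block} for $\mu=\Lambda$ once $\Lambda$ is large enough, depending on $\nu,\kappa,\alpha,q$.

\emph{Step 2: summation.} Put
$$X=\sum_{\mu\le\Lambda}\mu^{2qr}Y_\mu^q,\qquad Z=\sum_{\mu\le\Lambda}m_\mu\,\mu^{2qr}Y_\mu^q .$$
As long as $X\le L^{2q}$, \eqref{hardy} gives $h_\mu^{1/2}\le CL\mu^{-r}$. Moreover
$$L\mu^{5/2-r}\le m_\mu+1/T_L .$$
Indeed, if $L\mu^{5/2-r}>m_\mu$, then $\mu^{r-1/2-2\alpha}<L/\kappa$. This forces $L>\kappa$ and $L\mu^{5/2-r}\le\kappa^{1-\beta}L^\beta$.

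Multiply \eqref{block} by $\mu^{2qr}$, sum over $\mu$, and use \eqref{hardy} with $a=r$ and $a=r+(1-\alpha)/q$. Up to a martingale, and as long as $X\le L^{2q}$,
$$\d X\le\Big[\Big(C-\frac c\alpha\Big)Z+\frac C{T_L}X\Big]\d t .$$
We require $\alpha_1\le c/C$. Then $e^{-C(t-t_0)/T_L}X_t$, stopped when $X$ first exceeds $L^{2q}$ after $t_0$, is a nonnegative supermartingale. Hence
$$\P\Big(\sup_{t_0\le t\le t_0+T_L}X_t>L^{2q}\ \Big|\ \mathcal F_{t_0}\Big)\le CX_{t_0}L^{-2q}.$$
For $t_0=0$ and for almost every $t_0>0$ we have $\En_{t_0}=\|u_{t_0}\|^2$ a.s., and then $X_{t_0}\le C\|u_{t_0}\|_r^{2q}$. Also $X\ge\sum_{\mu<\Lambda}\mu^{2qr}Q_{b_\mu}(u)^q$ at all times. Letting $\Lambda\to\infty$ gives \eqref{persist}.

\emph{Step 3: the limit $\nu\to0$.} The estimate \eqref{persist} concerns only the law of $u$, so we may assume that $u^n\to u$ in $\mathcal X$ a.s. By dominated convergence, $\E\int_0^T\|u^n-u\|^2\,\d t\to0$ for every $T$. Interpolating with \eqref{main-bound} for an exponent in $(r,s_\alpha)$, we get $\E\int_0^T\|u^n-u\|_r^2\,\d t\to0$. Thus, along a subsequence, $\|u^n_{t_0}\|_r\to\|u_{t_0}\|_r$ a.s.\ for almost every $t_0$, and trivially for $t_0=0$. The supremum in \eqref{persist} is lower semicontinuous on $\mathcal X$. Fatou's lemma completes the proof.
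\end{proof}

Next we prove uniqueness among regular solutions. As in \cite{CM}, the difference of two solutions is estimated in a negative Sobolev norm.

\begin{lemma}\label{lem-uniq}
Let $\alpha\in(0,1/6)$ and $1/2+2\alpha<s<1$. Let $u,v$ be weak solutions of the stochastic Euler equations on $[0,\tau]$, with the same filtration, Brownian motions and datum. If $\|u_t\|_s\le R$ and $\|v_t\|_s\le R$ on $[0,\tau]$ for a constant $R$, then $u=v$ on $[0,\tau]$ a.s.
\end{lemma}

\begin{proof}
Let $w=u-v$ and $g(l)=|l|^{-3}$. The computation in Lemma \ref{lem-ito} does not use the energy inequality when $g_\infty=0$. Applied to $w$, it gives
$$\d\|w\|_{-3/2}^2=\Big[\Phi_g(w)+2\<w,u\cdot\nabla g(D)w\>+2\<v,w\cdot\nabla g(D)w\>\Big]\d t+\d\M $$
on $[0,\tau]$, with $\M$ a martingale. By Lemma \ref{lem-lattice}(ii),
$$\Phi_g(w)\le-c\kappa\|w\|_{-1/2-\alpha}^2+C\kappa\|w\|^2_{-3/2}.$$
Multiplication is bounded from $H^{s_1}\times H^{s_2}$ to $H^{s_1+s_2-3/2}$ when $s_1,s_2<3/2$ and $s_1+s_2>0$; see \cite[Chapter 2]{BCD}. Take $s_1=s$ and $s_2=\alpha-s$. The two nonlinear terms are then bounded by
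$$CR\,\|w\|_{\alpha-s}\|\nabla g(D)w\|_{3/2-\alpha}=CR\,\|w\|_{\alpha-s}\|w\|_{-1/2-\alpha}.$$
Since $-3/2<\alpha-s<-1/2-\alpha$, interpolation and Young's inequality bound this by $c\kappa\|w\|_{-1/2-\alpha}^2+C_{R,\kappa}\|w\|_{-3/2}^2$. Gronwall's lemma gives $\E\|w_{t\wedge\tau}\|_{-3/2}^2=0$ for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-structure}]
(i) Choose $r\in(s,1)$ and $\vartheta\in(0,1)$ with $1-(1-\vartheta)(r-1/2)<d$. Then choose $q\ge1/\vartheta$ with $r+1/q<1$. As $\alpha\to0$ we have $2/\beta\to r-1/2$. So for small $\alpha$, Proposition \ref{prop-persist} applies and
$$d':=1-\frac{2(1-\vartheta)}\beta<d .$$
Let $\Sigma$ be the set of $t\ge0$ such that $u$ is unbounded in $\B$ on every neighborhood of $t$ in $[0,\infty)$. This set is closed. Outside $\Sigma$, the solution is locally bounded in $H^{r'}$ for $s<r'<r$ and continuous in $H^{-1}$, hence continuous in $H^s$. If $u_0\in H^1$, then \eqref{persist} with $t_0=0$ and $L\to\infty$ shows that $0\notin\Sigma$ a.s.

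By Theorem \ref{thm-limit}, $A:=\E\int_0^\infty\|u_t\|_r^2\,\d t<\infty$. By \eqref{persist}, for almost every $t_0$,
\begin{equation}\label{sing}
\P\big(\Sigma\cap(t_0,t_0+T_L)\ne\emptyset\big)\le R^{-2}\,\E\|u_{t_0}\|_r^2+C(R/L)^{2q}.
\end{equation}
Take $L=\kappa$, so that $T_L=\infty$, and average over $t_0\in(0,T)$. This gives
$$\P\big(\Sigma\cap(T,\infty)\ne\emptyset\big)\le\frac A{TR^2}+C(R/\kappa)^{2q}.$$
Letting $T\to\infty$ and then $R\to0$ shows that $\Sigma$ is bounded a.s.

Now fix $T$ and let $\eps=2^{-n}$ with $n$ large. Define $L>1$ by $T_L=3\eps$, and put $R=L^{1-\vartheta}$. Let $J_n$ be the number of integers $1\le i\le T/\eps$ such that $\Sigma$ meets $[i\eps,(i+1)\eps]$. This interval is contained in $(t_0,t_0+T_L)$ for all $t_0\in((i-1)\eps,i\eps)$. Averaging \eqref{sing} over these $t_0$ and summing over $i$, we get
$$\E J_n\le\eps^{-1}\big(AL^{-2(1-\vartheta)}+CTL^{-2q\vartheta}\big)\le C_{A,T,\kappa}\,\eps^{-d'}.$$
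Thus $\sum_n2^{-nd}J_n<\infty$ a.s. The set $\Sigma\cap[0,T]$ is covered by $J_n+1$ intervals of length $2^{-n}$, so its $d$-dimensional Hausdorff measure is zero.

(ii) This time take $r=s$, and $q>2/(s-1/2)$ with $s+1/q<1$. For small $\alpha$, Proposition \ref{prop-persist} applies, $2q>\beta$, and we can pick $s'\in(1/2+2\alpha,s)$. By stopping, we may assume that $\|v_t\|_s<R$ on $[0,\tau]$ for a constant $R$.

Let $\rho_L=\inf\{t:\|u_t\|_\B>L\}$ and $\rho=\sup_L\rho_L$. By \eqref{persist} with $t_0=0$, we have $\rho>0$ a.s. For large $L$, lower semicontinuity gives $\|u_t\|_\B\le L$ on $[0,\rho_L]$. Lemma \ref{lem-uniq} with exponent $s'$, together with weak continuity, shows that $u=v$ on $[0,\rho\wedge\tau]$. It remains to prove that $\rho\ge\tau$ a.s.

Fix $T$, let $L>\kappa$ and $\eps=T_L$, and consider the event $\{\eps<\rho<\tau\wedge T\}$. On this event $u$ is bounded in $\B$ on $[0,\rho]$, but not on any longer interval. So for every $t_0\in(\rho-\eps,\rho)$ we have $\|u_{t_0}\|_s<R$ and $\sup_{[t_0,t_0+\eps]}\|u\|_\B=\infty$. Integrating \eqref{persist} over $t_0\in(0,T)$ gives
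$$\kappa^{\beta-1}L^{-\beta}\ \P(\eps<\rho<\tau\wedge T)\le CT(R/L)^{2q}.$$
Since $2q>\beta$, letting $L\to\infty$ yields $\P(0<\rho<\tau\wedge T)=0$. As $T$ is arbitrary, the proof is complete.
\end{proof}

\begin{remark}\rm
For $u_0\in H^1$, the case $t_0=0$, $L=\kappa$ of \eqref{persist} gives $\P(\Sigma\ne\emptyset)\le C(\|u_0\|_1/\kappa)^{2q}$. So a strong noise removes all singular times with high probability, as in \cite{FL,Agr}. Theorems \ref{thm-limit} and \ref{thm-structure} describe what happens on the remaining event, and for data which are large compared with the noise.
\end{remark}

\section{Appendix: proof of Lemma \ref{lem-lattice}}

We may assume $\hat u_l\ne0$. Put $e=l/|l|$ and $\xi=\hat u_l/|\hat u_l|\in\mathbb C^3$, so that $e\cdot\xi=0$. For every real unit vector $n$ we have $|n\cdot\xi|^2\le1-(n\cdot e)^2$, and hence
\begin{equation}\label{angle}
|\Pi_n\xi|^2\ge(n\cdot e)^2 .
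\end{equation}

(i) Consider the region where $4\lambda\le|l'|<8\lambda$ and the angle between $l'$ and $e$ lies in $[\pi/6,\pi/3]$. It contains a ball of radius $3\lambda/2$, hence at least $c\lambda^3$ lattice points. For each of them, \eqref{pi} and \eqref{angle} give $\pi_{l,l'}\ge c\kappa|l|^2\lambda^{-3-2\alpha}|\hat u_l|^2$. Apply this with $2^i\lambda$ in place of $\lambda$, for all $i\ge0$, and use $\sum_i2^{-2\alpha i}\ge1/(2\alpha)$.

(ii) Writing $l'=|l|w$, the series equals
$$2\kappa|l|^{2-2\alpha}|\hat u_l|^2\cdot\frac1{|l|^3}\sum_wF(w),\qquad F(w)=\frac{|e\times w|^2\,|\Pi_w\xi|^2}{|w-e|^{5+2\alpha}}\big(1-|w|^{-3}\big).$$
Here $w$ runs over the lattice $|l|^{-1}\Z^3$ with the two lattice points $0$ and $e$ removed. Since $|e\times w|\le\min(|w|,|w-e|)$, we have
$$|F(w)|\le C\begin{cases}|w|^{-1},&|w|\le1/2,\\ |w-e|^{-2-2\alpha},&1/2\le|w|\le2,\\ |w|^{-3-2\alpha},&|w|\ge2 .\end{cases}$$
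So $F$ is integrable, and the Riemann sums of $|F|$ are bounded uniformly in $l$ and $\xi$. This proves absolute convergence, and the claim for $|l|<L_0$, whatever $L_0$ is.

For $0<\eps<1/2$, the set $\{|w|\le\eps\}\cup\{|w-e|\le\eps\}\cup\{|w|\ge1/\eps\}$ contributes at most $C(\eps^{1-2\alpha}+\eps^{2\alpha})$ to the integral of $|F|$ and to its Riemann sums. Outside this set $F$ is Lipschitz, uniformly in $e$ and $\xi$. Therefore
$$\frac1{|l|^3}\sum_wF(w)-\int_{\R^3}F\,\d w\longrightarrow0\qquad\text{as }|l|\to\infty,$$
uniformly in $\xi$. It remains to bound the integral from below.

In polar coordinates,
$$\int_{\R^3}F\,\d w=\int_0^\infty(1-\rho^{-3})\rho^4J(\rho)\,\d\rho,\qquad J(\rho)=\int_{\mathbb S^2}\frac{|e\times n|^2|\Pi_n\xi|^2}{|\rho n-e|^{5+2\alpha}}\,\d n .$$
The identity $|\rho n-e|=\rho\,|\rho^{-1}n-e|$ gives $J(1/\rho)=\rho^{5+2\alpha}J(\rho)$. Substituting $\rho\mapsto1/\rho$ on $(0,1)$, we find
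$$\int_{\R^3}F\,\d w=\int_1^\infty(\rho^3-1)\big(\rho-\rho^{2\alpha-1}\big)J(\rho)\,\d\rho .$$
The integrand is positive, and $J(\rho)\ge c(1+\rho)^{-5-2\alpha}$ by \eqref{angle}. So the integral is bounded below by a positive constant independent of $e$ and $\xi$. This proves the claim for $|l|\ge L_0$, with $L_0$ large enough. \qed

\end{document}
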